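\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\inc}{\mathcal{A}}
\newcommand{\prot}{\mathcal{P}}
\newcommand{\inA}{\mathit{in}_{\mathsf A}}
\newcommand{\inB}{\mathit{in}_{\mathsf B}}
\newcommand{\oA}{\mathsf{A}}
\newcommand{\oB}{\mathsf{B}}
\newcommand{\oE}{\mathsf{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\parikh}[1]{\overrightarrow{#1}}
\newcommand{\stage}[1]{\medskip\noindent\textbf{#1}}

\title{Fast Exact Majority in Populations of Known Size\\
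Needs Only Sublogarithmically Many States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a population protocol $n$ anonymous agents meet in random pairs. The exact
majority problem requires them to stabilize, with probability one, on the
opinion that was initially more frequent. Protocols that do so in
polylogarithmic time depend in general on $n$, and the best known ones have
$\Theta(\log n)$ states. Alistarh, Aspnes and Gelashvili proved that this is
optimal for protocols that are monotone and output dominant. Doty et al.\ asked
whether the bound holds without these assumptions. We show that it does not, and
we determine the true bound. For every $n$ there is a leaderless protocol with
$O(\sqrt{\log n/\log\log n})$ states that computes exact majority among $n$
agents and stabilizes in polylogarithmic expected time. For almost all $n$ this
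is optimal, with no assumption on the protocol. When $n$ is a power of two, the
optimal number of states is $\Theta(\log\log n)$. The lower bounds come from
adapting the scaling and insertion technique for cut-offs of Petri nets to fast
random executions.
\end{abstract}

\section{Introduction}\label{sec:intro}

Population protocols model systems of many anonymous agents that have very
little memory and no control over whom they meet~\cite{AADFP06}. Their benchmark
task is \emph{exact majority}: each of $n$ agents starts with one of two
opinions, and all of them must learn which opinion was more frequent, even if it
led by a single vote. The two resources of interest are the number of states of
an agent and the \emph{time}, defined as the number of interactions divided by
$n$. A constant number of states is not enough to be fast, and so the protocol
is usually allowed to depend on $n$.

The number of states needed for polylogarithmic time depends on what counts as a
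solution. If a small probability of error is tolerated, a constant number
suffices~\cite{KU18}. If the outputs only have to \emph{converge}, that is, to
stop changing in the execution at hand, then $O(\log\log n)$ states
suffice~\cite{BEF21}. The standard requirement is stronger. The protocol must
never err, and it must \emph{stabilize}, that is, reach a configuration from
which no schedule can change an output. Under this requirement the number of
states has been reduced from $O(n)$~\cite{AGV15} to $O(\log^2 n)$~\cite{AAEGR17}
and then to $O(\log n)$~\cite{AAG18}. Doty, Eftekhari, G\k{a}sieniec, Severson,
Stachowiak and Uzna\'nski combined $O(\log n)$ states with the optimal time
$O(\log n)$~\cite{DEG21}.

Two lower bounds are relevant. Alistarh et al.\ showed that $\Omega(\log\log n)$
states are necessary~\cite{AAEGR17}. Alistarh, Aspnes and Gelashvili raised this
to $\Omega(\log n)$ under two assumptions~\cite{AAG18}. \emph{Monotonicity} says
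that the protocol for $n$ agents also works for fewer agents. \emph{Output
dominance} says that changing the positive counts in a stable configuration
cannot lead to a different stable output. Doty et al.\ name the removal of these
assumptions as one of the two major open problems on majority. They ask for
either an unconditional $\Omega(\log n)$ bound or a protocol with $o(\log n)$
states that stabilizes in polylogarithmic time
(\cite[Section~9]{DEG21}; see also~\cite{DES20}). The upper part of
Table~\ref{table:results} shows these bounds.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c}
\textbf{Earlier work} & Lower bound & Upper bound\\ \hline
Monotone and output dominant & $\Omega(\log n)$ \cite{AAG18} & $O(\log n)$ \cite{AAG18,DEG21}\\
Unrestricted & $\Omega(\log\log n)$ \cite{AAEGR17} & $O(\log n)$ \cite{AAG18,DEG21}\\
\multicolumn{3}{c}{}\\[-2mm]
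\textbf{This paper, unrestricted} & Lower bound & Upper bound\\ \hline
Every $n$ & $\Omega(\log\log n)$ & $O(\sqrt{\log n/\log\log n})$\\
Almost every $n$ & $\Omega(\sqrt{\log n/\log\log n})$ & $O(\sqrt{\log n/\log\log n})$\\
Powers of two & $\Omega(\log\log n)$ & $O(\log\log n)$
\end{tabular}
\caption{Number of states for exact majority with polylogarithmic expected
stabilization time.}
\label{table:results}
\end{table}

We settle the problem in favour of the second alternative. For every $n$ we give
a leaderless protocol with $O(\sqrt{\log n/\log\log n})$ states that stabilizes
in polylogarithmic expected time. We also prove a matching unconditional lower
bound for almost all $n$. For powers of two the construction needs only
$O(\log\log n)$ states, which is again optimal. Our protocols use the exact
value of $n$, as is customary for self-stabilizing protocols~\cite{CIW12}. They
are therefore not monotone, and we make no claim about monotone protocols.

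The starting point is a technique that Balasubramanian, Esparza and Raskin
introduced to decide the existence of cut-offs in rendez-vous
protocols~\cite{BER23}, building on work of Fraca and Haddad~\cite{FH15}. They
scale a run by a rational factor, and they insert into it an integer solution of
the marking equation, possibly with negative entries, at a moment when all
relevant states are well populated. They use this to make a population
\emph{larger}. We show that a fast random execution can also be made
\emph{smaller}. Our Scaling Lemma produces a smaller solution of the marking
equation. Our Insertion Lemma turns this solution into an execution and reverses
the majority at the same time. The new execution ends below the original stable
configuration, and so it has the wrong stable output. It follows that a small
protocol that is fast for $n$ agents is incorrect for all sizes between $3n/4$
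and $n-\sqrt n$. In effect, its transition table must contain half of the bits
of $n$. Since a table on $k$ states holds $O(k^2\log k)$ bits, this gives the
lower bound.

The upper bound shows that storing $n$ is the only expensive part. When $n$ is
known, the claim ``$\oA$ wins'' is false if and only if at least $n/2$ agents
have input $\oB$. So the agents guess the answer quickly, and then search slowly
for such a refutation. If the guess is right, no schedule can produce a
refutation. The configuration is then stable at once, although the search never
ends. The search uses the doubly exponential counters of Lipton~\cite{Lip76} in
the reversible form due to Mayr and Meyer~\cite{MM82}. These counters have been
used to build succinct protocols for threshold
predicates~\cite{BEJ18,Cze24}. For our purpose they must also run in polynomial
expected time, and we show how to achieve this.

Section~\ref{sec:prelim} fixes the model and states the main theorem.
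Section~\ref{sec:lemmas} proves the two lemmas, and Section~\ref{sec:lower}
derives the lower bounds from them. Section~\ref{sec:check} shows how a leader
checks a guess. Section~\ref{sec:upper} produces the leader and the guess, and
completes the upper bounds.

\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Multisets}
A multiset over a finite set $Q$ is a vector in $\nn^Q$. Vectors are added and
compared componentwise, and $\norm{\cdot}$ is the $\ell_1$-norm. We identify
$q\in Q$ with its unit vector. Logarithms have base two, and we write
\[ \kappa(n)=\sqrt{\log n/\log\log n}. \]

\subsection{Population protocols and the majority problem}

\begin{defi}
A \emph{protocol} is a tuple $\prot=(Q,\delta,\inA,\inB,\mathit{out})$. Here $Q$
is a finite set of \emph{states}, $\delta\colon Q^2\to Q^2$ is the
\emph{transition function}, $\inA,\inB\in Q$ are distinct \emph{input states},
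and $\mathit{out}\colon Q\to\{\oA,\oB,\oE\}$ is the \emph{output function}.
\end{defi}

A \emph{configuration} is a multiset $C$ over $Q$. We call $C(q)$ the
\emph{count} of $q$ and $\norm C$ the \emph{size} of $C$. In a \emph{step} an
ordered pair of distinct agents, the \emph{initiator} and the \emph{responder},
is drawn uniformly at random, and their states are updated by $\delta$. In a
population of size $n$, one unit of \emph{time} is $n$ steps. We write
$C\xrightarrow{*}C'$ if some sequence of steps leads from $C$ to $C'$.

A configuration is \emph{$o$-stable} if all agents have output $o$ in every
configuration reachable from it. An \emph{input} is a configuration $I$
supported on $\{\inA,\inB\}$. Its \emph{answer} is $\oA$, $\oB$ or $\oE$,
according to whether $I(\inA)$ is larger than, smaller than or equal to
$I(\inB)$.

\begin{defi}
A protocol is \emph{correct for size $n$} if, from every input of size $n$, it
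reaches with probability one an $o$-stable configuration, where $o$ is the
answer. Its \emph{stabilization time} for size $n$ is the largest expected time
that this takes, over all inputs of size $n$.
\end{defi}

Our upper bounds detect ties. Our lower bounds never use a tied input.

\begin{exa}\label{exa:backup}
The \emph{backup protocol} (see~\cite{DEG21}) has an active and a passive state
for each of the three outputs. Its input states are active $\oA$ and active
$\oB$. An active $\oA$ and an active $\oB$ turn into two active $\oE$'s. An
active $\oA$ or $\oB$ makes an active $\oE$ passive. A passive agent copies the
output of any active agent that it meets. From every reachable configuration, at
most $n/2$ steps of the first kind, then at most $n$ of the second, and then at
most $n$ of the third lead to a stable configuration with the right output. This
takes $O(n^3)$ steps in expectation.
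\end{exa}

\subsection{From population protocols to Petri nets}

We view a protocol with $k$ states as a Petri net with places $Q$ and
transitions $T=Q^2$. The transition $(p,q)$ consumes one \emph{token} in each of
$p$ and $q$, and creates one token in each of the two states of $\delta(p,q)$.
We regard the created tokens as new, even if a state does not change. Every
column of the incidence matrix $\inc$ has norm at most $4$. If a firing sequence
$\sigma$ leads from $C$ to $C'$, then its Parikh image $\parikh\sigma\in\nn^T$
satisfies the \emph{marking equation} $C'=C+\inc\parikh\sigma$.

\begin{prop}\label{prop:down}
If $C$ is $o$-stable and $C'\le C$, then $C'$ is $o$-stable.
\end{prop}
\begin{proof}
If $C'\xrightarrow{*}D$, then $C\xrightarrow{*}D+(C-C')$. So all agents of $D$
have output $o$.
\end{proof}

We can now state the main theorem.

\begin{thm}\label{thm:main}
There is a constant $c_0$ for which the following holds. Let
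$\log^{c_0}n\le t(n)\le 2^{\sqrt{\log n}}$ for all large $n$. Let $s(n)$ be the
least number of states of a protocol that is correct for size $n$ and has
stabilization time at most $t(n)$ for this size. Then:
\begin{enumerate}
\item $s(n)=O(\kappa(n))$, and $s(n)=O(\log\log n)$ if $n$ is a power of two;
\item $s(n)>\kappa(n)/10$ for all but $O(n_0^{0.6})$ of the sizes $n\le n_0$;
\item $s(n)=\Omega(\log\log n)$.
\end{enumerate}
\end{thm}

The bound in (3) has the same order as that of~\cite{AAEGR17}. We include it
because it follows quickly from our lemmas, and uses correctness for a single
size only.

\section{Scaling and insertion for fast executions}\label{sec:lemmas}

In this section $n$ is larger than a suitable absolute constant, and $\prot$ is
a protocol with $k\le\kappa(n)/10$ states. Write $n=2N+e$ with $e\in\{1,2\}$,
and let
\[ I=(N+e)\,\inA+N\,\inB . \]
We assume that $\prot$ leads from $I$ to an $\oA$-stable configuration in
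expected time at most $\tau=2^{\sqrt{\log n}}$. Put
\[ \psi=\lceil\tau^2\rceil,\qquad \gamma=\psi\,(4k)^{k+3},\qquad \mu=2k^2+2 . \]
Since $k\log\psi=o(\log n)$ and $k^2\log k\le(\log n)/200$, we have
\begin{equation}\label{eq:gamma}
\gamma^{6(k+1)}\le n^{0.04}.
\end{equation}

\subsection{Fast firing sequences}

A short random execution rarely involves agents in states of small count. The
first property below is the absence of bottlenecks, as
in~\cite{CCDS17,DS18}. Counts refer to the configuration just before the step.

\begin{lem}\label{lem:fast}
There is a firing sequence $\sigma$ from $I$ to an $\oA$-stable configuration
$C$ such that:
\begin{itemize}
\item[\textup{(F1)}] every step consumes a token in a state of count at least $n^{1/4}$;
\item[\textup{(F2)}] for every $1\le h\le n$, at most $\psi h$ steps consume a
token in a state of count less than $h$.
\end{itemize}
\end{lem}
\begin{proof}
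Consider the first $\lfloor 4\tau n\rfloor$ steps. They reach an $\oA$-stable
configuration with probability at least $3/4$. At any moment fewer than $kh$
agents are in states of count less than $h$. So (F1) fails with probability at
most $4\tau k^2\sqrt n/(n-1)=o(1)$, and the expected number of steps counted in
(F2) is at most $8k\tau h$. By Markov's inequality, with probability at least
$3/4$ this number is at most $32k\tau(\log n+2)h$ for all powers of two
$h\le 2n$. Rounding $h$ up to a power of two gives (F2), because
$64k\tau(\log n+2)\le\psi$.
\end{proof}

Fix such $\sigma$ and $C$, and let $\bx=\parikh\sigma$. The \emph{peak} of a
state is its largest count along $\sigma$. There are only $k$ peaks. So one of
the numbers $b=\lceil n^{1/8}\rceil\gamma^{6i}$ with $0\le i\le k$ is such that
no peak lies in $[b,\gamma^6b)$. Fix this $b$. By~\eqref{eq:gamma} we have
$\gamma^6b\le n^{1/4}$.

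Call a state \emph{light} if its peak is less than $b$, and \emph{heavy}
otherwise. Both input states are heavy. A transition or a step is \emph{light}
if it consumes or creates a token in a light state. By (F1) and (F2), at most
$\psi b$ tokens in light states are consumed, and fewer than $kb$ remain at the
end. Hence
\begin{equation}\label{eq:light}
\text{$\sigma$ has at most $3\psi b$ light steps.}
\end{equation}
Finally, let
\[ f=\gamma^5b,\qquad \Gamma=\{q\in Q: C(q)\ge f\}. \]
All states of $\Gamma$ are heavy.

\subsection{The Scaling Lemma}

We cannot simply multiply $\bx$ by a factor smaller than one. The execution may
depend on a single leader, and a leader cannot be scaled. We therefore split the
solution of the marking equation into elementary solutions, and scale only those
of large multiplicity. The same splitting underlies the proximity theorem of
Cook et al.~\cite{CGST86}.

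\begin{lem}[\textbf{Scaling Lemma}]\label{lem:scaling}
Let $N''$ be an integer with $N/2+f\le N''\le N-f$. There are an integer $N'$
with $|N'-N''|\le 4^k$, a vector $\bx'\in\nn^T$ and a configuration $C'$ such
that $C'=I'+\inc\bx'$ for $I'=(N'+e)\,\inA+N'\,\inB$, and
\begin{enumerate}
\item $\bx'\ge\bx/2$, and $\bx'$ agrees with $\bx$ on the light transitions;
\item $C/2\le C'\le C$, and $C'(q)\le C(q)-\gamma^3b$ for all $q\in\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
The tuple $(\bx,N,e,C)$ is a nonnegative solution of the homogeneous system
\[ \inc\bx+N(\inA+\inB)+e\,\inA-C=\mathbf 0 . \]
The matrix of this system has $k$ rows and $r=k^2+k+2$ columns, each of norm at
most $4$. So its minors have absolute value at most $4^k$. By Cramer's rule,
every extreme ray of the cone of nonnegative solutions is generated by an
integer vector with entries at most $4^k$. By Carath\'eodory's theorem, our
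tuple is a sum $\sum_i\lambda_i\bg_i$ of at most $r$ such generators, with
$\lambda_i\ge0$. Note that $r4^k\le\gamma$.

Call $i$ \emph{big} if $\lambda_i\ge\gamma^4b$. For every big $i$ choose an
integer $m_i$ with $\gamma^3b\le m_i\le\lambda_i/2$, and subtract $m_i\bg_i$
from the tuple. The result is an integer solution in which every coordinate has
lost at most half of its value.

A coordinate smaller than $\gamma^4b$ vanishes in all big generators, and so it
does not change. This applies to $e$ and, by~\eqref{eq:light}, to the light
transitions. The indices that are not big contribute less than $f$ to each
coordinate. So a coordinate of value at least $f$ is positive in some big
generator, and it loses at least $\gamma^3b$. This proves (1) and (2).

It remains to choose the $m_i$. With the smallest choices $N$ loses at most $f$.
With the largest choices it loses at least $(N-f)/2-\gamma\ge N/2-f$. Raising
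one $m_i$ by one changes the loss by at most $4^k$. So some choice gives
$|N'-N''|\le4^k$.
\end{proof}

\subsection{The Insertion Lemma}

To turn a solution of the marking equation into a firing sequence, we use the
three-part construction of~\cite{FH15,BER23}: populate all relevant states, move
along a straight line, and remove the surplus. In~\cite{BER23} the first and
last parts use extra copies of the given run. We cannot afford these, since they
would leave extra tokens in light states. The next two lemmas replace them.

The first lemma populates the heavy states and uses each light step exactly
once. The idea is that a state can reach a count far above the number of light
steps only through some repeatable pattern of non-light steps.

\begin{lem}\label{lem:saturate}
Let $I''$ be an input in which both counts are at least $n/4$. There is a firing
sequence $\rho$ from $I''$, of length at most $\gamma^2b$, that contains every
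light transition exactly as often as $\sigma$ does, and ends with at least $\mu$
tokens in every heavy state.
\end{lem}
\begin{proof}
Let $K=\gamma b$. A state \emph{opens} when its count first reaches at least $K$
along $\sigma$. It is \emph{closed} before and \emph{open} from then on. The
input states are open from the start, all heavy states open eventually, and no
light state does.

A step is \emph{early} if it consumes or creates a token in a state that is
closed just before the step. In particular, all light steps are early. By (F1) a
step consumes at most one token in a closed state. We call this token, if it
exists, the \emph{private input} of the step. It was created by an early step.
By (F2) at most $\psi K$ steps have a private input. A token created in a closed
state either becomes a private input, or is still present when that state opens
or $\sigma$ ends. So the number of early steps is at most
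$2\psi K+k(K+1)\le4\psi K$.

A \emph{chain} is a sequence of tokens of $\sigma$ in which each token but the
last is the private input of a non-light step that creates the next one. The
transitions of a chain turn a token in its first state into a token in its last
state. Each of them also consumes one token in a state that was open before the
corresponding step. If two tokens of a chain have the same state, the
transitions between them can be left out. So fewer than $k$ of the transitions
achieve the same conversion. We call this \emph{shortening} the chain.

\stage{Finding pumps.}
Let $q$ be a heavy state other than the input states, and let $\eta_q$ be the
step at which it opens. This step is early, and at least $K$ tokens are in $q$
after it. Trace each of these tokens backwards along a maximal chain. The first
token of such a chain is created either by a light step, or by a non-light step
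without private input.

Suppose that the second case occurs for some chain. Then that step, followed by
the shortened chain, creates a token in $q$ from tokens in states that were open
before $\eta_q$. We call this sequence the \emph{tail} for $q$.

Otherwise, by~\eqref{eq:light}, the chains have at most $6\psi b$ different
first tokens. Since $K>2^k\cdot6\psi b$, more than $2^k$ of them have the same
first token. These chains form a binary tree with more than $2^k$ leaves. So one
of them passes through more than $k$ steps at which the tree branches. Two of
these steps, $\xi$ and a later one $\xi_q$, have private inputs in the same
state $p$. One token created by $\xi$ starts a chain to the private input of
$\xi_q$. The other one, in some state $p'$, starts a chain to a token in $q$.
The \emph{cycle} for $q$ is the transition of $\xi$ followed by the first of
these chains, shortened. It takes a token in $p$, gives it back, and creates a
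token in $p'$. Its other inputs are in states that were open before $\xi_q$. The
\emph{tail} for $q$ is the second chain, shortened.

The \emph{pump} for $q$ consists of the tail and, in the second situation, the
cycle. It has at most $2k$ transitions, none of them light. It consumes at most
$2k$ tokens in states that opened strictly before $q$, and it yields a token
in~$q$.

\stage{Building $\rho$.}
List the heavy states as $q_1,\dots,q_m$ in the order in which they open. Let
$Z=10\psi K$ and $D_i=Z(2k+1)^{m-i}$, so that
\[ D_i=Z+2k\sum_{j>i}D_j . \]
Take the early steps of $\sigma$ in their original order. For every $q=q_i$ that
is not an input state, insert $D_i$ copies of its cycle, if it has one, just
before $\xi_q$, and $D_i$ copies of its tail just after $\eta_q$. This defines
$\rho$. The tails produce a \emph{stock} of $D_i$ tokens in $q_i$. The stocks of
the input states are taken from $I''$.

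An early step uses its original private input, and a cycle borrows the private
input of $\xi_q$. All inputs that were open in $\sigma$ are taken from the
stocks, each of which has been produced by the time it is needed. From the stock
of $q_i$ the early steps take at most $8\psi K$ tokens, and the pumps take at
most $2k\sum_{j>i}D_j$. So at least $2\psi K\ge\mu$ tokens remain. The length of
$\rho$ and every $D_i$ are at most $Z(2k+1)^k\le\gamma^2b\le n/4$.
\end{proof}

The second lemma provides frequent transitions that move tokens from the heavy
states into $\Gamma$. It is a version of the transition ordering lemma
of~\cite{CCDS17}, in the suffix form of~\cite{AAG18}, and it has the same proof.

\begin{lem}\label{lem:drain}
The heavy states outside $\Gamma$ can be listed as $d_1,\dots,d_l$ so that the
following holds. For every $i$ there is a non-light transition $\alpha_i$ with
$\bx(\alpha_i)\ge f$ that has one input in $d_i$, and whose other input and both
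outputs lie in $\Gamma\cup\{d_1,\dots,d_{i-1}\}$.
\end{lem}
\begin{proof}
Take a maximal list $d_1,\dots,d_l$ of distinct heavy states outside $\Gamma$
with this property. Let $R=Q\setminus(\Gamma\cup\{d_1,\dots,d_l\})$, and suppose
that $R$ contains a heavy state. Then the total count of $R$ is at least
$\gamma^6b$ at some moment, while it is less than $kf$ at the end. So $\sigma$
has a suffix along which this total is always less than $\gamma^6b$, and
initially at least $\gamma^6b-2$.

By (F1), no step of the suffix consumes two tokens in $R$. So a step that lowers
the total has exactly one input and no output in $R$. There are more than
$\gamma^6b-2-kf\ge k^2f$ such steps, and some transition accounts for at least
$f$ of them. By~\eqref{eq:light} it is not light. Its input in $R$ therefore
extends the list, a contradiction.
\end{proof}

\begin{lem}[\textbf{Insertion Lemma}]\label{lem:insertion}
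Let $I'$ be an input and $\bx'\in\nn^T$. Suppose that $\bx'\ge\bx/2$, that
$\bx'$ agrees with $\bx$ on the light transitions, and that $C'=I'+\inc\bx'$
satisfies $C'\ge C/2$. Let $I''$ be an input with both counts at least $n/4$ and
$\norm{I''-I'}\le\gamma$. Then $I''\xrightarrow{*}C''$ for a configuration $C''$
that agrees with $C'$ outside $\Gamma$ and satisfies
$\norm{C''-C'}\le\gamma^3b$.
\end{lem}
\begin{proof}
We construct a run
$I''\xrightarrow{\rho}M_1\xrightarrow{*}M_2\xrightarrow{\rho'}C''$ in which
$M_1$ and $M_2$ have at least $\mu$ tokens in every heavy state. The change of
input and the sequence $\rho$ cause an error. We push this error into $\Gamma$
with an integer combination of the $\alpha_i$. Negative coefficients do no harm,
because the $\alpha_i$ are frequent.

\stage{First stage: populating the heavy states.}
Let $I''\xrightarrow{\rho}M_1$ be given by Lemma~\ref{lem:saturate}. For a
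vector $\by$ indexed by $T$, let $\by^\circ$ be obtained by setting its light
entries to zero. Since $\parikh\rho$ and $\bx'$ have the same light entries, the
error is
\[ \bw:=M_1+\inc\bx'^\circ-C'=(I''-I')+\inc\parikh\rho^{\,\circ}. \]
It is supported on the heavy states, and $\norm\bw\le5\gamma^2b$.

For $i=l,\dots,1$ in turn, cancel the entry of the error at $d_i$ by adding an
integer multiple of the column of $\alpha_i$. This column has the entry $-1$ at
$d_i$. Its other nonzero entries lie in $\Gamma\cup\{d_1,\dots,d_{i-1}\}$ and
have total norm at most $3$. So each cancellation at most triples the norm. We
obtain an integer vector $\bz$, supported on the $\alpha_i$, such that
$\bw+\inc\bz$ is supported on $\Gamma$. Both $\norm{\bw+\inc\bz}$ and all
$|\bz(\alpha_i)|$ are at most $3^k\norm\bw\le\gamma^3b$. Define
\[ C''=C'+\bw+\inc\bz . \]
It agrees with $C'$ outside $\Gamma$, and it is at least
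$f/2-\gamma^3b\ge f/4$ on $\Gamma$.

\stage{Last stage: emptying the heavy states.}
Let $n_i=\mu3^{l-i}$. Starting from $C''$, fire $\alpha_1$ backwards $n_1$
times, then $\alpha_2$ backwards $n_2$ times, and so on. The backward firings of
$\alpha_i$ add $n_i$ tokens to $d_i$. Only later ones remove tokens from $d_i$,
and they remove at most $2\sum_{j>i}n_j=n_i-\mu$. A state of $\Gamma$ loses at
most $\mu3^k\le\gamma$ tokens in total. So all these backward firings are
possible. They yield a run $M_2\xrightarrow{\rho'}C''$ in which $M_2$ has at
least $\mu$ tokens in every heavy state.

\stage{Middle stage: the straight line.}
Let $\by=\bx'^\circ+\bz-\parikh{\rho'}$. This vector is nonnegative, since
$\bx'(\alpha_i)\ge f/2\ge\gamma^3b+\gamma$. It satisfies $M_1+\inc\by=M_2$, and
its transitions involve only heavy states. Let $Y$ be its largest entry. For
$j=1,\dots,Y$, fire once every transition $t$ with
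$\lfloor j\by(t)/Y\rfloor>\lfloor(j-1)\by(t)/Y\rfloor$. Throughout the $j$-th
pass, the vector of transitions fired so far differs from $(j-1)\by/Y$ by at
most one in each of its $k^2$ entries. So every count is within $2k^2$ of its
value in a convex combination of $M_1$ and $M_2$. Hence every heavy state always
has at least two tokens, and all firings are possible.
\end{proof}

\section{The lower bounds}\label{sec:lower}

\subsection{A fast protocol determines the size of the population}

\begin{thm}\label{thm:shrink}
Let $n$ be sufficiently large. Let $\prot$ have at most $\kappa(n)/10$ states
and be correct for size $n$, with stabilization time at most
$2^{\sqrt{\log n}}$. Then $\prot$ is not correct for any size $n'$ with
$3n/4\le n'\le n-\sqrt n$.
\end{thm}
\begin{proof}
The assumptions of Section~\ref{sec:lemmas} hold. Write $n'=2N''+e''$ with
$e''\in\{1,2\}$, and let $I''=N''\,\inA+(N''+e'')\,\inB$. This input has answer
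$\oB$, and both of its counts are at least $n/4$. Since $f\le n^{1/4}$, the
Scaling Lemma applies to $N''$. It gives $I'$, $\bx'$ and $C'$ with
$\norm{I''-I'}\le2\cdot4^k+4\le\gamma$. The Insertion Lemma then gives
$I''\xrightarrow{*}C''$.

For $q\notin\Gamma$ we have $C''(q)=C'(q)\le C(q)$. For $q\in\Gamma$ we have
$C''(q)\le C'(q)+\gamma^3b\le C(q)$. By Proposition~\ref{prop:down}, $C''$ is
$\oA$-stable. So $\prot$ fails on $I''$ with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(2)]
Let $n_0$ be large. Call a size $n\in[3n_0/4,n_0]$ \emph{exceptional} if
$s(n)\le\kappa(n)/10$, and choose an optimal protocol for each such size. Let
$k=\lfloor\kappa(n_0)/10\rfloor$. Up to renaming of states, the number of
protocols with at most $k$ states is at most
\[ k\cdot k^{2k^2}\cdot3^k\le n_0^{0.01+o(1)} . \]
Apply Theorem~\ref{thm:shrink} to the largest size for which a given protocol
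was chosen. It shows that this protocol was chosen at most $\sqrt{n_0}+1$ times.
So at most $n_0^{0.6}$ sizes in the interval are exceptional. Summing over
geometrically decreasing intervals proves the claim.
\end{proof}

\subsection{A bound for every size}

Here we need only the Insertion Lemma and the following known bound for
coverability. If a protocol with $k$ states can populate a given state from some
configuration, then it can do so from that configuration within $2^{2^{O(k)}}$
steps. This is the bound of K\"unnemann et al.~\cite{KMSSW23}. See~\cite{SS24}
for the version in terms of the backward algorithm, which does not depend on the
initial configuration.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(3)]
We may assume that $k=s(n)\le\kappa(n)/10$. Apply the Insertion Lemma with
$I'=I$, $\bx'=\bx$ and $I''=N\,\inA+(N+e)\,\inB$. The input $I''$ has size $n$
and answer $\oB$. So the resulting configuration $C''$ can populate a state with
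output $\oB$. By the coverability bound, so can some $D\le C''$ of size
$2^{2^{O(k)}}$. Since $C$ is $\oA$-stable, we have $D\not\le C$. But $C''$ and
$C$ agree outside $\Gamma$. Hence $D(q)>C(q)\ge n^{1/8}$ for some $q\in\Gamma$,
and so $k=\Omega(\log\log n)$.
\end{proof}

\section{Checking a guess with a leader}\label{sec:check}

We turn to the upper bounds, and again assume that $n$ is large. Every agent
will remember its input forever. In this section we suppose that there is a
unique \emph{leader}, which holds a \emph{guess} of the answer. Write $\#\oA$
and $\#\oB$ for the two input counts. Since they add up to $n$,
\begin{equation}\label{eq:wrong}
\begin{array}{lcl}
\text{the guess $\oA$ is wrong} &\iff& \#\oB\ge\lceil n/2\rceil,\\
\text{the guess $\oB$ is wrong} &\iff& \#\oA\ge\lceil n/2\rceil,\\
\text{the guess $\oE$ is wrong} &\iff& \#\oA\ge\lfloor n/2\rfloor+1
  \ \text{ or }\ \#\oB\ge\lfloor n/2\rfloor+1 .
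\end{array}
\end{equation}
So the leader can refute a wrong guess by marking enough agents with the same
input. It has to count them exactly under every schedule, although it can never
be sure that it has met all agents of some kind.

\subsection{Reversible counters}

A \emph{counter graph} is a finite directed graph in which every edge is either
unlabelled or labelled by an operation $z^{\varepsilon}$. This operation adds
$\varepsilon\in\{+1,-1\}$ to the counter $z$. A \emph{walk} may traverse an edge
in either direction. Going backwards applies the inverse operation, and counters
must remain nonnegative.

Let $W_j=2^{2^j}$. For $0\le m<W_j$ we define a counter graph
$G_j(m,z^\varepsilon)$ with an \emph{entry} and an \emph{exit}. Its purpose is
to apply $z^\varepsilon$ exactly $m$ times. It uses \emph{work counters} $u_i$
and $v_i$ for $i<j$, all different from $z$. The construction is a variant of
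that of~\cite{Lip76,MM82} that accepts an arbitrary $m$.

The graph $G_0(m,z^\varepsilon)$ is a single edge from the entry to the exit. It
is labelled by $z^\varepsilon$ if $m=1$ and unlabelled if $m=0$. For
$m=aW_j+r$ with $0\le a,r<W_j$, the graph $G_{j+1}(m,z^\varepsilon)$ has entry
$s_0$ and exit $s_6$. It consists of the path
\[ s_0\xrightarrow{G_j(r,\,z^\varepsilon)}s_1\xrightarrow{G_j(a,\,u_j^{+1})}s_2
\xrightarrow{G_j(a,\,v_j^{-1})}s_6 \]
and the loop
\[ s_2\xrightarrow{u_j^{-1}}s_3\xrightarrow{G_j(W_j-1,\,z^\varepsilon)}s_4
\xrightarrow{z^\varepsilon}s_5\xrightarrow{v_j^{+1}}s_2 . \]
An arrow carrying a graph stands for a fresh copy of that graph, attached by its
entry and exit. Entries and exits have degree one, and all nodes have degree at
most four.

\begin{lem}\label{lem:gadget}
Let $z_0$ be an integer. Consider a walk in $G_j(m,z^\varepsilon)$ that starts
with all work counters at zero, either at the entry with $z=z_0$ or at the exit
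with $z=z_0+\varepsilon m$.
\begin{enumerate}
\item At every visit of the entry $z=z_0$, and at every visit of the exit
$z=z_0+\varepsilon m$. In both cases all work counters are zero.
\item At all times $z$ lies between $z_0$ and $z_0+\varepsilon m$, and
$u_i+v_i\le\min(W_i,\sqrt m)$ for all $i<j$.
\end{enumerate}
Moreover, if $z_0\ge0$ and $z_0+\varepsilon m\ge0$, then some such walk leads
from the entry to the exit.
\end{lem}
\begin{proof}
We use induction on $j$. The case $j=0$ is clear. For $G_{j+1}$, write $u,v,W$
for $u_j,v_j,W_j$, and let $d=\varepsilon(z-z_0)$. We claim that at
$s_0,\dots,s_6$ the work counters of index less than $j$ are zero, and
\[
\begin{array}{c|c|c|c|c|c|c|c}
 & s_0 & s_1 & s_2 & s_3 & s_4 & s_5 & s_6\\ \hline
u+v & 0 & 0 & a & a-1 & a-1 & a-1 & 0\\
d & 0 & r & r+Wv & r+Wv & r+Wv+W-1 & r+W(v+1) & m
\end{array}
\]
By the induction hypothesis, a passage through a copy of $G_j$ acts like a
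single edge, and an excursion that returns to the same end has no effect. Two
passages need a comment. Going back from $s_2$ to $s_1$ subtracts $a$ from $u$.
This forces $u=a$ and $v=0$ beforehand, and so $d=r$. Going from $s_2$ to $s_6$
subtracts $a$ from $v$. This forces $v=a$ and $u=0$ beforehand, and so $d=m$.
All other passages preserve the table by substitution. This proves~(1).

The table gives $0\le d\le m$ and $u+v\le a\le\min(W,\sqrt m)$ at the seven
nodes. By the induction hypothesis these bounds also hold inside the copies of
$G_j$. The copy in the loop is entered only if $a\ge1$. So every copy that is
entered has a parameter of at most $m$, and (2) follows. For the last claim, go
around the loop $a$ times.
\end{proof}

\subsection{Running the counters in polynomial time}

The leader will perform a random walk on a counter graph. A direct simulation
would be too slow, because an operation would succeed at a rate proportional to
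the number of agents available for it. This creates a drift, and walking against
the drift takes exponential time. We remove the drift by letting every operation
race against a meeting with one special agent. Timing out by means of a special
agent goes back to~\cite{AADFP06}.

\begin{lem}\label{lem:check}
There are rules for a leader and its followers with the following properties.
Suppose that the $n$ agents join the check one after another at arbitrary
moments, the first as leader and the others as followers.
\begin{enumerate}
\item If the guess of the leader is right, then no schedule makes it raise an
alarm.
\item If the guess is wrong, then from every reachable configuration in which
all agents have joined, it raises an alarm after $n^{O(1)}$ steps in
expectation.
\end{enumerate}
The rules use $O(\kappa(n))$ states, and $O(\log\log n)$ states if $n$ is a
power of two.
\end{lem}
\begin{proof}
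Let $J$ be least with $W_J>n$. Then $J=O(\log\log n)$ and $W_J\le n^2$. The
leader first appoints one follower as the \emph{bell} and $O(J)$ others as
\emph{helpers}. The remaining followers are \emph{ordinary}.

\stage{The graph.}
For each condition $\#X\ge h$ in~\eqref{eq:wrong} that belongs to the guess,
take the graph $G_J(h',z_X^{+1})$. Here $h'$ is $h$ minus the number of inputs
$X$ among the leader and the bell. If there are two graphs, identify their
entries. The walk starts at the entry with all counters at zero. The leader
raises the alarm when it reaches an exit.

Every follower other than the bell is \emph{marked} or \emph{unmarked}, and
$z_X$ is the number of marked agents with input $X$. In addition, every ordinary
follower is either \emph{free} or represents one unit of one work counter.
Followers start unmarked and free. Thus we have $2J+5$ \emph{places}: marked and
unmarked agents of each input, free agents, and the work counters. Every
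operation moves one agent from a place $p$ to a different place $p'$.

By Lemma~\ref{lem:gadget}, an exit can be reached only if its condition
$\#X\ge h$ holds. This proves (1). The lemma also shows that the work counters
never need more than $J\sqrt n$ agents. So if the condition holds and all agents
have joined, then the exit can be reached from the start. Since walks are
reversible, it can then be reached from every reachable position.

\stage{Storing the graph.}
A node is named by the sequence of at most $J$ nested copies that contain it,
together with a constant amount of further information. Its incident edges and
their labels can be computed from this name in space $O(J)$, given access to the
bits of $h'$. Indeed, the parameter of a copy is the lower half of the binary
representation of its parent's parameter, or the upper half, or a string of
ones. So the parameter of a copy of $G_0$ is either $1$, or a bit of $h'$ whose
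index can be read off the name.

The leader runs a fixed Turing machine for this task. Each of the $O(J)$ tape
cells is a helper that stores its position and its symbol. The leader stores the
head position and the control state. It makes a move when it meets the helper
under the head. The initial content of the tape may depend on $n$, since the
leader writes it while appointing the helpers. All this takes $O(J)$ states.

There are at most six possible values of $h'$. If $n=2^\ell$, they all have the
form $2^{\ell-1}+O(1)$. Their bits can then be computed from $\ell$, which fits
on the tape.

For general $n$ we store their $O(\log n)$ bits in the transition function, in
the spirit of~\cite{LDS23}. Let $w$ be least such that $w4^w$ bits suffice. Then
$2^w=O(\kappa(n))$ and $w=O(J)$. Arrange the bits in a table
$F\colon\{0,1\}^w\times\{0,1\}^w\to\{0,1\}^w$. Two further helpers each hold a
bit string of length at most $w$, and the first also holds a flag. To read
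$F(x,y)$, the leader copies $x$ and $y$ from the tape into these helpers, one
bit per meeting. When the two helpers meet with full strings and the flag is
off, the first one takes the value $F(x,y)$ and sets the flag, and the second
one clears its string. The leader then moves the result to the tape bit by bit
and clears the flag. These helpers need $O(2^w)$ states.

No agent has two of these jobs, and so the numbers of states add up to the
claimed bounds. A computation of the machine has $2^{O(J)}$ moves, and each
meeting that it requires takes $O(n^2)$ steps in expectation.

\stage{The walk.}
At a node the leader picks a number in $\{1,2,3,4\}$, using its role in its next
two interactions as fair coins. It selects the incident edge with this number,
and stays if there is none. An unlabelled edge is crossed at once. If crossing
requires moving an agent from $p$ to $p'$, the leader waits until it meets
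either an agent in $p$ or the bell. In the first case it moves the agent and
crosses the edge. In the second case it stays.

Once all agents have joined, this is a Markov chain on pairs $(s,M)$, where $s$
is a node and $M$ gives the number of agents in each place. An attempt to move
an agent from $p$ succeeds with probability $M(p)/(M(p)+1)$. Define
\[ \pi(s,M)=\prod_{p}\bigl(M(p)+1\bigr). \]
If an edge leads from $(s,M)$ to $(s',M')$ with $M'=M-p+p'$, then
\[ \pi(s,M)\frac{M(p)}{M(p)+1}
=M(p)\,M'(p')\prod_{p''\ne p,p'}\bigl(M(p'')+1\bigr)
=\pi(s',M')\frac{M'(p')}{M'(p')+1}. \]
So the chain is reversible with respect to $\pi$. Moreover, for every possible
move, the weight of its source times its probability is at least $1/4$.

Let $\Pi$ be the total weight of the reachable pairs. There are $2^{O(J)}$
nodes. The places $u_i$ and $v_i$ hold at most $W_i$ agents each, where
$\prod_{i<J}W_i<W_J\le n^2$. The other five places hold at most $n$ agents each.
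Hence $\Pi=n^{O(1)}$. By the commute time identity~\cite[Chapter~10]{LP17}, the
chain gets from a pair to an adjacent one in at most $4\Pi$ moves in
expectation. There are at most $\Pi$ reachable pairs. So a reachable exit is hit
after at most $4\Pi^2$ moves in expectation. Whatever the past, a move takes
$n^{O(1)}$ steps in expectation. This proves (2).
\end{proof}

\section{The upper bounds for leaderless protocols}\label{sec:upper}

It remains to produce a unique leader with a right guess. This part is allowed
to fail, as long as failure is rare and is eventually noticed. We say that an
event holds \emph{with overwhelming probability} (w.o.p.) if it fails with
probability $n^{-\omega(1)}$. We use Chernoff bounds, and the standard fact that
information passed on at every meeting reaches all agents within time $\log^2n$
w.o.p.~\cite{AAE08}. We refer to this as an \emph{epidemic}.

\subsection{Clocks}

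We need two clocks. Whenever two agents meet that do not yet belong to a clock,
the initiator becomes a \emph{member} of the first clock and the responder a
member of the second. From any reachable configuration, both clocks have at
least $n/4$ members after time $\log^2n$ w.o.p.

A clock has a parameter $\theta=\lceil\log^cn\rceil$, where $c\ge3$ is a
constant. Let $d=\lceil\log(16\theta^2)\rceil$ and $L=\lceil2\log\log n\rceil$.
Every agent has a \emph{round}, initially $0$, and adopts any larger round that
it sees. Members also have a \emph{timer}, which is restarted whenever they
enter a round. It works as follows.
\begin{itemize}
\item At first the member counts its consecutive interactions as initiator. When
this streak reaches $d$, it moves to \emph{level} $0$.
\item When two members in the same round and on the same level meet, the
initiator moves up one level and the responder becomes idle.
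\item A member that reaches level $L$ enters the next round.
\end{itemize}
The timer has $O(\log\log n)$ states. Streaks are used for timing
in~\cite{ARV22}, and levels with doubly exponentially decreasing populations
in~\cite{GS18,DEG21}.

\begin{lem}\label{lem:clock}
There is a constant $c'$, depending on $c$, such that:
\begin{enumerate}
\item After the first agent enters round $r$, w.o.p.\ no agent enters round
$r+1$ within time $\theta$. This also holds if some agents stop running the
clock.
\item Suppose that all agents run the clock. From every reachable configuration
with largest round $r$, w.o.p.\ some agent enters round $r+1$ within time
$\log^{c'}n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $m=2^L$, so that $\log^2n\le m\le2\log^2n$.

(1) Suppose that level $L$ is reached within $\theta n$ steps. Then $m$ distinct
agents complete a streak and meet as in a knockout tournament. Describe this
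event by the ordered list of these agents, the $m$ steps at which their streaks
begin, and the $m-1$ steps of the tournament. These $2m-1$ steps are distinct.
For a fixed description, the unordered pairs drawn at these steps fit it with
probability $(2/n)^m(2/(n(n-1)))^{m-1}$. Given all unordered pairs, the roles in
different steps are independent fair coins. Since a step has only one initiator,
all streaks succeed with conditional probability at most $2^{-dm}$. There are at
most $n^m(\theta n)^{2m-1}$ descriptions. So the total probability is at most
\[ n\,(8\theta^22^{-d})^m\le n2^{-m}=n^{-\omega(1)}. \]

(2) Suppose that no agent enters round $r+1$. W.o.p., after time
$O(d2^d\log^2n)$ all agents are in round $r$, and at least $n/4$ members have
completed their streaks. Give weight $2^i$ to a member on level $i$. Meetings
preserve the total weight, which is therefore at least $n/4$. So at every later
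moment some level holds at least $n/(4mL)$ members, and the next step makes a
member idle with probability at least $(8mL)^{-2}$. This can happen at most $n$
times. Hence w.o.p.\ the round ends within a further time of $2(8mL)^2$.
\end{proof}

The \emph{fast clock} has $c=3$. Let $c_1$ be the corresponding constant $c'$.
By Lemma~\ref{lem:clock}, w.o.p.\ the following holds throughout any
polylogarithmic time span. Only two consecutive rounds are present at any
moment, and every round has a \emph{common period}, of length at least
$\log^3n-\log^2n$, during which all agents are in that round. So the agents
store the fast round only modulo $4$, and adopt a round that is one ahead of
their own. On the event just described, this makes no difference.

The \emph{slow clock} has $c=c_1+3$. Only its rounds $0$ and $1$ will be stored.

\subsection{Guessing the answer}

We use the cancellation and doubling method of~\cite{AAE08}, and elimination by
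coin tosses as in~\cite{GS18}. Every agent starts as a \emph{candidate} with an
arbitrary fixed guess. Its \emph{sign} is $+1$ if its input is $\oA$, and $-1$
otherwise. The following rules need a constant amount of memory. Agents exchange
the information in them only if they are in the same fast round.
\begin{itemize}
\item In an even round, two agents with opposite nonzero signs both take
sign~$0$.
\item In an odd round, an agent that entered with a nonzero sign copies it,
once, to an agent with sign~$0$.
\item In every round, the set of nonzero signs with which agents entered the
round is collected by epidemic. On leaving the round, an agent sets its guess to
$\oA$ if its set is $\{+1\}$, to $\oB$ if it is $\{-1\}$, and to $\oE$
otherwise.
\item In every round, each candidate tosses a coin, using its role in its first
interaction after entering. The news that heads occurred in this round spreads
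by epidemic. A candidate with tails that has this news resigns.
\end{itemize}

\begin{lem}\label{lem:guess}
Let $t=\log^{O(1)}n$, and suppose that all agents follow these rules. W.o.p., at
all times between $\log^{c_1+3}n$ and $t$ there is exactly one candidate, and
its guess is right.
\end{lem}
\begin{proof}
W.o.p.\ more than $\log^2n$ rounds are completed by time $\log^{c_1+3}n$, and in
every completed round all tosses and epidemics finish within the common period.
On this event some candidate survives each round. Whatever the past, two given
candidates toss different values with probability at least $1/2$, and then one
of them resigns. So two candidates survive $\log^2n$ such rounds with
probability at most $n^22^{-\log^2n}$.

Let $S_r$ be the sum of the signs with which the agents enter round $r$, and let
$r$ be even. Suppose first that $|S_r|\le n/8$. As long as both nonzero signs
are held by more than $n/16$ agents, each step of the common period is a
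cancellation with constant probability. So w.o.p.\ at most $n/4$ agents enter
round $r+1$ with a nonzero sign. In the common period of that round at least
$n/2$ agents have sign $0$. Hence w.o.p.\ all signs are copied, and
$S_{r+2}=2S_r$.

Suppose now that $|S_r|>n/8$. Then more than $n/8$ agents hold the majority sign
throughout the common period, and w.o.p.\ the opposite sign dies out. From then
on the majority sign is the only nonzero sign, and it never disappears.

If $S_0\ne0$, the second case occurs within $O(\log n)$ rounds, and two rounds
later all guesses are right. If $S_0=0$, then $S_r=0$ in every round. So the
collected set is empty or contains both signs, and the guess is $\oE$.
\end{proof}

\subsection{The protocol}

Every agent stores its input and runs the backup protocol of
Example~\ref{exa:backup}. In addition it is in one of three modes, and it keeps
only the memory of its current mode.
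\begin{itemize}
\item \emph{Guessing.} This is the initial mode. When two guessing agents meet,
they run both clocks and the guessing rules. A candidate that is in slow round
$1$ switches to checking, as a leader with its current guess. An agent that
would enter slow round $2$ switches to alarm.
\item \emph{Checking.} The agents follow the rules of Lemma~\ref{lem:check}, and
a leader that raises the alarm switches to alarm. A guessing agent that meets a
checking agent becomes a follower and copies its guess. Two leaders that meet
switch to alarm.
\item \emph{Alarm.} Every agent that meets an agent in this mode switches to it.
\end{itemize}
A checking agent outputs its guess. All other agents give the output of the
backup protocol. A guessing agent has at most one timer, and so the guessing
mode has $O(\log\log n)$ states. By Lemma~\ref{lem:check}, the total number of
states is $O(\kappa(n))$, and $O(\log\log n)$ for powers of two.

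\begin{lem}\label{lem:recover}
From every configuration reachable from an input of size $n$, the protocol
reaches a stable configuration with the right output after $n^{O(1)}$ steps in
expectation.
\end{lem}
\begin{proof}
Suppose first that all agents are guessing. The slow clock does not depend on
the fast one. So by Lemma~\ref{lem:clock}\,(2), some agent leaves the guessing
mode in polylogarithmic expected time. An epidemic then removes all agents from
this mode. After that no new leader can appear. Also, a leader remains a leader
unless it switches to alarm. There are three cases.

If some agent is in alarm mode, or if there are two leaders, then all agents are
in alarm mode after $n^{O(1)}$ steps in expectation. The outputs are then those
of the backup protocol, which stabilizes correctly after $O(n^3)$ further steps
in expectation.

Otherwise all agents are checking, exactly one leader has ever appeared, and all
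agents have its guess. If this guess is wrong, then Lemma~\ref{lem:check}\,(2)
leads to the first case after $n^{O(1)}$ steps in expectation.

If the guess is right, then by Lemma~\ref{lem:check}\,(1) no schedule leads to
an alarm. So no output can change, and the configuration is already stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(1)]
By Lemma~\ref{lem:recover} the protocol is correct for size $n$. We bound its
stabilization time. All of the following events hold w.o.p.

By Lemma~\ref{lem:clock}, slow round $1$ begins at a time between
$\log^{c_1+3}n$ and $\log^{O(1)}n$. By Lemma~\ref{lem:guess} there is exactly
one candidate from then on, and its guess is right. Within time $\log^2n$ the
new round reaches this candidate, which becomes a leader. Within a further time
$\log^2n$ all other agents become followers. By Lemma~\ref{lem:clock}\,(1) no
agent enters slow round $2$ in the meantime, and by Lemma~\ref{lem:check}\,(1)
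the leader raises no alarm. We are then in the last case of the proof of
Lemma~\ref{lem:recover}, and the configuration is stable.

So the protocol stabilizes within a fixed polylogarithmic time, except with
probability $n^{-\omega(1)}$. By Lemma~\ref{lem:recover}, its expected
stabilization time is at most
\[ \log^{O(1)}n+n^{-\omega(1)}\cdot n^{O(1)}\le\log^{c_0}n \]
for a suitable constant $c_0$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Without assumptions on the protocol, exact majority with polylogarithmic
stabilization time has state complexity $\Theta(\sqrt{\log n/\log\log n})$ for
almost all population sizes, and $\Theta(\log\log n)$ for powers of two. In
particular, there is no unconditional $\Omega(\log n)$ lower bound. Scaling and
insertion show that a small fast protocol must encode the size of the
population, and the construction shows that little else is needed. We have not
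tried to optimize the exponent $c_0$, and we do not know whether $o(\log n)$
states are compatible with time $O(\log n)$. It would also be interesting to
know which other predicates can be stabilized quickly by guessing and refuting.

\end{document}
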